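\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\RP}{\mathbb{RP}^1}
\newcommand{\hex}{\mathcal H}
\newcommand{\liq}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\wh}{\mathsf w}
\newcommand{\bl}{\mathsf b}
\newcommand{\st}{\mathsf t}
\newcommand{\sx}{\mathsf x}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ai}{Ai}

\begin{document}

\title[Asymptotics of elliptically distributed lozenge tilings]{Asymptotics of Elliptically Distributed\\ Lozenge Tilings of a Hexagon}
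\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large scale behavior of lozenge tilings of a hexagon under the elliptic weights of Borodin, Gorin and Rains, up to and including the boundary of the positivity range. Points of the hexagon correspond to lines meeting three arcs of a real plane cubic. The six endpoints of the arcs lie on a conic, and the arctic boundary is the dual conic. We compute the limit shape, show that the corners are frozen, and prove convergence to ergodic Gibbs measures in the bulk, to the extended Airy process at the edge, and to the Gaussian free field for the height function. We also prove the positivity criterion and the existence of trinodal arctic boundaries, both suggested by simulations of Betea. The results rest on a contour integral formula for the inverse Kasteleyn matrix with a rational integrand.
\end{abstract}

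\maketitle

\section{Introduction}

Borodin, Gorin and Rains \cite{BGR} defined elliptic weights on lozenge tilings of a hexagon which have the uniform, $q^{\rm Volume}$ and $q$-Racah weights as limits. Betea \cite{Bet} built an exact sampler for them and proved that the model is determinantal, with a kernel made of elliptic biorthogonal functions. Both papers leave the asymptotics of the elliptic model open. Here we replace that kernel by a contour integral of a rational function and obtain the asymptotics.

For uniform weights the limit shape is due to Cohn, Larsen and Propp \cite{CLP}. Bulk limits, edge limits and height fluctuations are treated in \cite{Gor,P1,P2}, and more general polygons in \cite{KO,AH,Hu}. For $q$-Racah weights the bulk limits were found in \cite{BGR}. Dimitrov and Knizel \cite{DK} treated fluctuations on a vertical section. Gorin and Huang \cite{GH} and Duits, Duse and Liu \cite{DDL} obtained the Gaussian free field. Edge limits for $q$-weights appear in \cite{BD,HXX}. To our knowledge none of these results, including the equation of the arctic boundary, was known at the elliptic level, or for the general trigonometric weights $p=0$.

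The answer is geometric. To each point $t$ of the hexagon we attach a real line $\ell_t$ meeting three arcs of a plane cubic. The six endpoints of the arcs lie on a conic $Q$. We prove the following.
\begin{itemize}
\item The liquid region consists of the $t$ for which $\ell_t$ meets $Q$ in two non-real points. The arctic boundary has a node whenever two of the arcs touch (Theorem~\ref{geometry}).
\item In the liquid region the tiling converges locally to an explicit ergodic Gibbs measure (Theorem~\ref{bulk}). Outside it is frozen except with exponentially small probability (Theorem~\ref{frozen}).
\item At each point of the arctic boundary interior to the hexagon, the correlation functions converge to those of the extended Airy process (Theorem~\ref{airy}).
\item The height function has an explicit limit shape (Theorem~\ref{shape}). Its fluctuations converge to the Gaussian free field in the complex structure of $Q$ (Theorem~\ref{gff}).
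\end{itemize}

Several ingredients come from earlier work. The addition formula \eqref{add}, which is also used in \cite{Bet}, turns the elliptic weights into differences of parameters attached to lattice strips. Such weights are Kenyon's critical weights \cite{K3}; see also \cite{MPP}. The functions $F_t$ below are his discrete exponentials. Our inverse is analogous to Petrov's formula for uniform tilings \cite{P1} and to the formulas of \cite{BdT,BBG}, whose domains do not include the hexagon. Dual curves describe arctic boundaries in \cite{KO}. Plane curves through marked points of a cubic appear, motivated by dimers, in \cite{ORa}. The saddle point analysis follows \cite{ORe,P1}, and the moment method for the free field follows \cite{K2,P2}.

Section~\ref{sec:model} defines the model and settles positivity. Section~\ref{sec:kernel} contains the exact formulas, and Section~\ref{sec:arctic} the geometry. Contours are constructed in Section~\ref{sec:contours}. They are applied to local statistics in Section~\ref{sec:local} and to the height function in Section~\ref{sec:height}. Appendix~\ref{app} treats the regular trinodal hexagon. At $p=0$ its liquid region is exactly an equilateral triangle.

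We finish with notation. Fix $-1<p<1$. Put $\Lambda=\Z+\tau\Z$ if $p=e^{2\pi\ii\tau}$, and $\Lambda=\Z$ if $p=0$. Let $\sigma$, $\wp$ be the Weierstrass functions of $\Lambda$. The \emph{real points} are, modulo $\Lambda$, those of $\R$ and, when $p>0$, those of $\tau/2+\R$. Choose a real $\lambda$ below all values of $\wp$ at real points, and set
\[
X(u)=\frac1{\wp(u)-\lambda}.
\]
This function is even and $\Lambda$-periodic. It increases on $[0,1/2]$ from $X(0)=0$, and for $p>0$ it exceeds $X(1/2)$ on $\tau/2+\R$. Changing $\lambda$ composes $X$ with an automorphism of the upper half-plane $\HH$. The addition formula reads
\begin{equation}\label{add}
X(u)-X(v)=\sigma(u-v)\sigma(u+v)f(u)f(v),\qquad f(u)=X(u)/\sigma(u)^2,
\end{equation}
and $f$ is finite and nonzero at real points. Indices of triples are read modulo $3$, and $e_1,e_2,e_3$ is the standard basis. We write $\wedge,\vee$ for minimum and maximum. The letters $C,\eta$ denote positive constants independent of the mesh.

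\section{The model}\label{sec:model}

\subsection{Probabilistic model}

Realize the triangular lattice as $\{v\in\Z^3:v_1+v_2+v_3=0\}$. The hexagon with sides $N_1,N_2,N_3$ is
\[
-N_1-N_3\le v_1\le0,\qquad -N_2\le v_2\le N_1,\qquad 0\le v_3\le N_2+N_3 .
\]
An edge has \emph{type} $i$ if it is parallel to $e_{i+1}-e_{i+2}$. A lozenge has the type of its short diagonal. The short diagonals of the lozenges of a tiling are called \emph{covered}.

Given $\eps$ and $t^\circ\in\C^3$, put $t=t^\circ+\eps v$ and $\xi_i=t_{i+1}-t_{i+2}$. A lozenge of type $i$ has weight $\sigma(\xi_i)$, evaluated at its center. The probability of a tiling is proportional to the product of the weights of its lozenges. Adding a cube at an interior vertex $v$ multiplies this product by
\begin{equation}\label{ratio}
r(v)=\prod_{i=1}^3\frac{\sigma(\xi_i-\eps)}{\sigma(\xi_i+\eps)},
\end{equation}
and these ratios determine the measure. With $q=e^{2\pi\ii\eps}$ and $\tilde u_i=e^{2\pi\ii\xi_i}$, \eqref{ratio} equals $q^3\prod_i\theta_p(\tilde u_i/q)/\theta_p(q\tilde u_i)$. So this is the measure of \cite[Section~2.2]{Bet}. The case of real $q,\tilde u_i$ and $p\ne0$ takes the same form after rescaling the period lattice.

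\subsection{Positivity of the weight}

Following \cite[Section~2.3]{Bet}, we take $\eps$ real and the $\xi_i$ to be real points. We may assume $0<\eps\le1/2$. Call $\xi_i$ \emph{small} if it lies in $(-\eps,\eps)+\Lambda$. Necessity in the next statement was observed numerically in \cite{Bet}.

\begin{Proposition}
Suppose that at most one $N_i$ equals $1$ and that no factor of \eqref{ratio} vanishes at an interior vertex. Then $r>0$ at all interior vertices if and only if no $\xi_i$ is small at any interior vertex.
\end{Proposition}

\begin{proof}
For real $\xi$ the sign of $\sigma(\xi-\eps)\sigma(\xi+\eps)$ is that of $\sin^2\pi\xi-\sin^2\pi\eps$. If two of the $\xi_i$ lie on the second component, their joint contribution to \eqref{ratio} is real, never vanishes, and equals $1$ at $\eps=0$. Hence $r(v)>0$ exactly when an even number of the $\xi_i$ are small. Call such a vertex even.

Suppose all interior vertices are even and one of them has two small coordinates. Measure $\xi$ in units of $\eps$, so that the period is $n=1/\eps\ge2$. Up to periods, order and sign,
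\[
\xi=(\alpha,\beta,-\alpha-\beta),\qquad 0<\alpha,\beta<1,\qquad 1<\alpha+\beta<n-1 .
\]
This vertex lies in a unit triangle of interior vertices. The other two are $\xi+d_i$ and $\xi-d_j$ with $i\neq j$, where $d_i=3e_i-(1,1,1)$. All coordinates of $\xi+d_3$ are small, so by symmetry $i=1$. The vertex $\xi+d_1=(\alpha+2,\beta-1,-\alpha-\beta-1)$ is even only if $\alpha+\beta+2<n<\alpha+3$. Then $n>3$, and in each of
\[
\xi-d_2=(\alpha+1,\beta-2,1-\alpha-\beta),\qquad \xi-d_3=(\alpha+1,\beta+1,-\alpha-\beta-2)
\]
exactly the third coordinate is small. This is a contradiction.
\end{proof}

\subsection{Canonical coordinates}

Along an edge $\xi_i$ changes by at most $2\eps$. So for a positive measure each real $\xi_i$ stays in one interval $(k+\eps,k+1-\eps)$, $k\in\Z$, on interior vertices, and in $(k-\eps,k+1+\eps)$ on the whole hexagon.

Rotate the hexagon so that $\xi_3$ is real. Without changing \eqref{ratio}, normalize $t$ so that $t_1+t_2=0$ on the side $v_3=0$ and $0<t_2-t_1<1$ at interior vertices. If $t_3$ is real, we can also arrange $t_2<t_3<t_1+1$ there, using if necessary the reflection $t\mapsto(t_2-\frac12,t_1+\frac12,t_3+\frac12)$. With $(a,b,c)=\eps(N_1,N_2,N_3)$ the hexagon becomes
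\begin{gather*}
\hex=\{t\in I_1\times I_2\times I_3:\ t_1+t_2+t_3=\gamma\},\\
I_1=[-s-a-c,-s],\qquad I_2=[s-b,s+a],\qquad I_3=[\gamma,\gamma+b+c].
\end{gather*}
We write $I_i=[t_i^-,t_i^+]$ and order $I_3$ by real part. There are two cases:
\begin{equation}\label{cases}
\begin{aligned}
&\textbf{Case 1:}&&\gamma\in\R,&& b\le 2s,\quad s+a\le\gamma,\quad \gamma+b+c\le1-s-a-c;\\
&\textbf{Case 2:}&&\gamma\in3\tau/2+\R,\ p>0,&& b\le2s,\quad s+a\le1-s-a-c .
\end{aligned}
\end{equation}
Positivity means that each inequality holds up to an error smaller than $\eps$. The inequalities say that the arcs $I_1,I_2,I_3$ have disjoint interiors in $\C/\Lambda$. In particular they force $\eps=O(1/\max N_i)$.

In all limit theorems we take \emph{any sequence of such positive measures with $p$ fixed, $\eps\to0$, and $(a,b,c,s,\gamma)$ converging to a limit with $a,b,c>0$}. The limit satisfies \eqref{cases}, and equalities are allowed. Geometric objects refer to the limiting parameters, and exact formulas and estimates to the current ones.

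Write $X_i=X(t_i)$. For real $u,u'$ we have $X(u)<X(u')$ whenever $u'-u$ and $u'+u$ lie in $(0,1)$. Hence \eqref{cases} has two consequences.
\begin{itemize}
\item[(X1)] In the interior of $\hex$ we have $X_2<X_1<X_3$.
\item[(X2)] We have $X(I_2)\le X(s+a)\le X(I_3)$. The sets $X(I_1)$, $X(I_2)$ overlap in $X[s,s+a]$. The sets $X(I_1)$, $X(I_3)$ can overlap only in Case~1, within $X[s+a,s+a+c]$. An interior point of an overlap has exactly one preimage in each of the two arcs.
\end{itemize}

\section{Correlation kernel}\label{sec:kernel}

A \emph{grid triple} is a $t\in I_1\times I_2\times I_3$ with $t_i-t_i^-\in\eps\Z$. Those with sum $\gamma$ are the vertices. A grid triple $\wh$ with sum $\gamma-\eps$ labels the white triangle with vertices $\wh+\eps e_i$. A grid triple $\bl$ with sum $\gamma+\eps$ labels the black triangle with vertices $\bl-\eps e_i$. These triangles share an edge of type $i$ when $\bl-\wh=\eps(e_{i+1}+e_{i+2})$. In that case put
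\[
K(\bl,\wh)=X(\wh_{i+1}+\eps/2)-X(\wh_{i+2}+\eps/2),
\]
and otherwise put $K(\bl,\wh)=0$.

By \eqref{add} this entry is $\sigma(\xi_i)\sigma(\gamma-t_i)f(t_{i+1})f(t_{i+2})$, evaluated at the center of the lozenge. The last three factors are nonzero and cancel from \eqref{ratio}. So $K$, restricted to triangles in the hexagon, is a Kasteleyn matrix for our measure. By \cite{K1}, distinct edges $(\wh^r,\bl^r)$ are all covered with probability
\begin{equation}\label{local}
\det\big[K(\bl^r,\wh^r)K^{-1}(\wh^r,\bl^{r'})\big]_{r,r'} .
\end{equation}

Let $M(I)$ be the set of midpoints of the cells of length $\eps$ that make up an interval $I$. For a grid triple $t$ define
\begin{equation}\label{F}
F_t(z)=\frac{\prod_{i=1}^3\prod_{m\in M[t_i^-,t_i]}(z-X(m))}{\prod_{m\in M[s,s+a]}(z-X(m))\prod_{m\in M(I_3)}(z-X(m))}.
\end{equation}
At infinity $F_v\to1$ for a vertex $v$, while $F_\wh$ and $1/F_\bl$ are $O(1/z)$. Put $x=t_2$ and $y=-t_1$. For vertices and triangles $x\le y$. Since $X$ is even, cancellation leaves zeros $Y_1,Y_3$ and poles $Y_2,Y_4$, where $Y_k=Y_k(t)$ is the multiset $X(M(\cdot))$ of the $k$th interval in the list
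\begin{equation}\label{four}
[s-b,x\wedge s],\qquad[x\vee s,y\wedge(s+a)],\qquad[y\vee(s+a),s+a+c],\qquad[t_3,t_3^+].
\end{equation}
The errors in \eqref{cases} are smaller than $\eps$, so
\begin{equation}\label{order}
X(m)<X(m')\quad\text{if $m\in M(I_2)$, and $m'\in M(I_3)$ or $m<m'\in M(-I_1)$.}
\end{equation}
Thus $Y_1<Y_2<Y_3\cup Y_4$, and the poles in $Y_2$ are simple. Let $F^{(k)}_\wh$ be the sum of the principal parts of $F_\wh$ at $Y_k$, so that $F_\wh=F^{(2)}_\wh+F^{(4)}_\wh$.

\begin{Theorem}\label{inverse}
Let $\Gamma_\bl$ be a positively oriented loop with the points $X(m)$, $m\in M[t_1^-,\bl_1]$, inside and the points $X(m)$, $m\in M[t_2^-,\bl_2]$, outside. Then
\[
K^{-1}(\wh,\bl)=\frac1{2\pi\ii}\oint_{\Gamma_\bl}\frac{\one_{\wh_3\ge\bl_3}F_\wh(z)-F^{(2)}_\wh(z)}{F_\bl(z)}\,dz .
\]
\end{Theorem}

\begin{proof}
The loop exists by \eqref{order}, and we choose it to avoid all the $X(m)$. Write the right side as $T(\wh)-R(\wh)$, according to the two terms of the numerator. If $\wh_3\ge\bl_3$, the poles of $F_\wh/F_\bl$ come from $[\wh_1,\bl_1]$, inside the loop, and from $[\wh_2,\bl_2]$, outside. Also $F_\wh/F_\bl=O(z^{-2})$. So $T(\wh)=0$ unless $\wh_1<\bl_1$ and $\wh_2<\bl_2$.

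Let $\bl'$ be a black triangle of the hexagon. A neighbor $\wh$ lying outside the hexagon has $\wh_i=t_i^+$ for some $i$. If $i=1$ or $2$, then $T(\wh)=0$ and $Y_2(\wh)$ is empty. If $i=3$, then $F_\wh=F_\wh^{(2)}$ and the indicator is $1$. In all cases $T(\wh)=R(\wh)$. We may therefore sum $K(\bl',\wh)(T(\wh)-R(\wh))$ over all three neighbors of $\bl'$.

With $z_i=X(\bl'_i-\eps/2)$ we have
\[
\sum_\wh K(\bl',\wh)F_\wh(z)=F_{\bl'-\eps(1,1,1)}(z)\sum_i(z_{i+1}-z_{i+2})(z-z_i)=0 .
\]
Taking principal parts shows that $R$ contributes nothing. Neither does $T$ when $\bl'_3\ne\bl_3$, as the three indicators are then equal. If $\bl_3'=\bl_3$, only $\wh=\bl'-\eps(e_1+e_2)$ has indicator $1$, and $T(\wh)\neq0$ forces $\bl'=\bl$. In that case $F_\wh/F_\bl=1/((z-z_1)(z-z_2))$ with only $z_1$ inside the loop. So $K(\bl,\wh)T(\wh)=1$.
\end{proof}

Define the height function $H$ on vertices by $H=0$ on the side $t_2=t_2^-$ and
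\begin{equation}\label{H}
H(v+\eps(e_{i+1}-e_{i+2}))-H(v)=\one_{\text{the edge is covered}}-\one_{i=1}.
\end{equation}
For $k$ even and $l$ odd, and mutually exterior positively oriented loops around $Y_k$ and $Y_l$, put
\[
J_{kl}(v)=\frac1{(2\pi\ii)^2}\oint_{Y_l}\oint_{Y_k}\frac{F_v(z)}{F_v(z')}\frac{dz\,dz'}{(z-z')^2}.
\]

\begin{Proposition}\label{mean}
We have
\[
\E H(v)=J_{41}=-|Y_1|-J_{21}=|Y_2|-|Y_1|+J_{23}=-|Y_4|-J_{43},
\]
where the last expression requires $Y_3<Y_4$.
\end{Proposition}

\begin{proof}
The residue theorem, with the double pole at $z=z'$, gives $J_{21}+J_{41}=-|Y_1|$, $J_{21}+J_{23}=-|Y_2|$ and $J_{41}+J_{43}=-|Y_4|$. It remains to prove the first equality.

Let $(\wh,\bl)$ be an edge of type $3$, with ends $v=\wh+\eps e_1$ and $v'=\wh+\eps e_2$. The integrand in Theorem~\ref{inverse} is then $F^{(4)}_\wh/F_\bl$, whose poles lie in $Y_1\cup Y_3$. Move the loop to $Y_1$ and write $F_\wh^{(4)}$ as a Cauchy integral around $Y_4$. The identity
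\[
\frac{K(\bl,\wh)F_\wh(z)}{F_\bl(z')(z-z')}=\frac1{(z-z')^2}\left(\frac{F_v(z)}{F_v(z')}-\frac{F_{v'}(z)}{F_{v'}(z')}\right)
\]
shows that the edge is covered with probability $J_{41}(v)-J_{41}(v')$. So $\E H-J_{41}$ is constant on each line $t_3=\rm const$. Such a line has an end on $t_2=t_2^-$ or on $t_1=t_1^+$. There $Y_1$ or $Y_2$ is empty, so $J_{21}=0$ and $J_{41}=-|Y_1|=H$.
\end{proof}

\section{The arctic boundary}\label{sec:arctic}

\subsection{The action}

Let $\mu_t$ be the image under $X$ of the signed Lebesgue measure with signs $+,-,+,-$ on the intervals \eqref{four}. Put
\[
S_t(z)=\int\log(z-\xi)\,d\mu_t(\xi),\qquad z\in\HH,\qquad\text{so that}\quad \partial S_t/\partial t_i=\log(z-X_i).
\]
For $t\in\hex$ the total mass is zero. The density has at worst inverse square root singularities, so $S_t$ is continuous up to $\RP$.

In Case~1 with $t_3<s+a+c$, the common part $[t_3,s+a+c]$ of the last two intervals cancels. After this cancellation $\mu_t$ is supported on four intervals $\Sigma_1,\dots,\Sigma_4$, with signs $+,-,+,-$. They lie in the four consecutive arcs $D_1,\dots,D_4$ into which $\RP$ is cut by the points
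\[
\infty,\qquad X(s),\qquad X(s+a),\qquad \max X(I_1).
\]
For interior $t$ each $\Sigma_k$ has positive length. The boundary of $\hex$ consists of four consecutive pieces, and on the $k$th piece $\mu_t$ has no mass in $D_k$. The pieces are the side $t_2=t_2^-$; the three sides $t_1=t_1^+$, $t_3=t_3^-$, $t_2=t_2^+$; the side $t_1=t_1^-$; and the side $t_3=t_3^+$. Finally $\mu_t\ne0$ always: if $D_1$ and $D_4$ carry no mass, then $D_2$ carries mass $-(a\wedge c)$.

\begin{Lemma}\label{zeros}
For interior $t$, the function $S_t'$ has at most two zeros in $\C\setminus\operatorname{supp}\mu_t$, counted with multiplicity. For $t\in\partial\hex$ it has none in $\HH$. Every $z\in\HH$ is a zero of some $S'_t$.
\end{Lemma}

\begin{proof}
Given three zeros, there is a real polynomial $R$ of degree $3$ or $4$ whose roots are zeros of $S'_t$. Partial fractions give $\int (N/R)\,d\mu_t=0$ for all polynomials $N$ of degree at most $3$. But some such $N$ gives $N/R$ the sign of $\mu_t$ on each $\Sigma_k$. This is a contradiction.

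Now fix $z\in\HH$ and map $\RP$ to the unit circle by $\xi\mapsto(\xi-z)/(\xi-\bar z)$. Let $B(t)\in\C$ be the first moment of the image of $\mu_t$. It vanishes exactly when $S_t'(z)=0$. Let $n_k$ be the midpoint of the image of $D_k$, with $k$ modulo $4$. On the $k$th piece of $\partial\hex$, the measure $(-1)^{k+1}\mu_t$ is nonnegative on $D_{k+2}$, nonpositive elsewhere, and has mass zero. Hence $B(t)$ has positive scalar product with $(-1)^{k+1}n_{k+2}$, and in particular $B(t)\neq0$.

The angle in $(-\pi,\pi)$ from one of these four vectors to the next is the counterclockwise angle between the corresponding $n_k$, minus $\pi$. These angles add up to $2\pi-4\pi$. So $B$ winds once around $0$ along $\partial\hex$, and it vanishes somewhere inside.
\end{proof}

\subsection{The conic}

Map $\C/\Lambda$ to a real plane cubic by
\[
P(u)=\big(1:\wp(u-\gamma/3):\wp'(u-\gamma/3)\big).
\]
We use the following classical fact, which also holds for the smooth points of the nodal cubic obtained at $p=0$. The points $P(u_1),\dots,P(u_{3d})$ are cut out by a form of degree $d$ exactly when $\sum u_k\equiv d\gamma$ modulo $\Lambda$. If $\sum u_k=d\gamma$, the value of the form on $\sigma(u-\gamma/3)^3P(u)$ is a constant times $\prod\sigma(u-u_k)$.

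So for $t\in\hex$ the points $P(t_i)$ lie on a real line $\ell_t$. The six endpoints $t_i^\pm$ add up to $2\gamma$, so the points $P(t_i^\pm)$ are cut out by a real conic $Q$. This conic is smooth. Otherwise one of its lines would pass through $O=P(\gamma)=P(t_3^-)$, and two of the other five endpoints would add up to $0$ modulo $\Lambda$. Each of these ten relations is excluded by \eqref{cases}.

For $z=X(u)$ let $L_z$ be the line through $O$, $P(u)$, $P(-u)$. Let $Q[z]$ be its second intersection with $Q$. Then $z$ is a real projective coordinate on $Q$, and $Q[X(e)]=P(e)$ for each of the other five endpoints $e$. Define
\[
\liq=\{t\in\hex:\ \ell_t\cap Q(\R)=\varnothing\}.
\]
The hexagon has six corners $V=\{t_j=t_j^+,\ t_l=t_l^-\}$, $j\neq l$. The remaining index $i$ is the \emph{type} of $V$. Call $V$ \emph{nodal} if $t_j^+\equiv t_l^-$ modulo $\Lambda$. Nodal corners correspond to equalities in \eqref{cases}.

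\begin{Theorem}\label{geometry}
\emph{(i)} $S'_t$ has a zero $\zeta(t)\in\HH$ if and only if $t\in\liq$, and then $\ell_t\cap Q=\{Q[\zeta],Q[\bar\zeta]\}$. The map $\zeta\colon\liq\to\HH$ is a diffeomorphism. It extends to a homeomorphism $\overline\liq\to\HH\cup\RP$.

\emph{(ii)} $\partial\liq=\{t:\ell_t\text{ is tangent to }Q\}$ is a Jordan curve meeting each closed side of $\hex$ once. It passes through a corner exactly when the corner is nodal. It is smooth and analytic elsewhere. At a nodal corner its equation has an ordinary double point with two real branches.
\end{Theorem}

\begin{proof}
Let $\liq'$ be the set of $t$ for which $S'_t$ has a zero $\zeta\in\HH$. By Lemma~\ref{zeros}, $\liq'$ is interior to $\hex$, the zero is unique and simple, and $\zeta\colon\liq'\to\HH$ is onto. The three numbers $1/(\zeta-X_i)$ are distinct and lie on a circle, so they are not collinear. By the implicit function theorem $\liq'$ is open and $\zeta$ is a local diffeomorphism.

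Put $\psi(m)=\sigma(u+m)/\sigma(u-m)$. By \eqref{add}, $\partial_u\log(X(u)-X(m))$ equals $\partial_m\log\psi(m)$ plus a function of $u$ alone. Integrating in $m$ gives
\begin{equation}\label{key}
\exp\big(X'(u)S_t'(X(u))\big)=\psi(\gamma)\prod_{i=1}^3\frac{\psi(t_i)}{\psi(t_i^-)\psi(t_i^+)}=\frac{h(P(u))}{h(P(-u))},\qquad h=\frac{Q}{\ell_t\,L_0},
\end{equation}
where curves are identified with their equations. Both $Q$ and $L_0$ vanish at $O$. So on $L_z$ the function $h$ is a ratio of two linear forms, which vanish at $Q[z]$ and at $\ell_t\cap L_z$.

Suppose $\zeta=X(u)$ is not a critical value of $X$. By \eqref{key}, $h$ takes equal values at two distinct points of $L_\zeta$, so it is constant there. Hence $Q[\zeta]\in\ell_t$. By continuity this holds on all of $\liq'$.

Every real line missing $Q(\R)$ is spanned by $Q[z]$ and $Q[\bar z]$ for one $z\in\HH$. So $t\mapsto\ell_t$ maps $\liq'$ onto the set of these lines. This map is injective on $\hex$. Indeed, $\ell_t$ determines the $t_i$ up to order and periods, and \eqref{cases} together with $\sum t_i=\gamma$ removes the ambiguity. It is thus a homeomorphism onto its image. This proves (i) and identifies $\partial\liq$ with the dual conic. The map is a local analytic isomorphism wherever the $P(t_i)$ are distinct, that is, away from nodal corners.

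For an endpoint $e$, the side $t_i=e$ consists of lines through $P(e)\in Q$. Only one such line is tangent to $Q$, and it equals $\ell_t$ for some $t\in\hex$. If $e$ belongs to only one arc, this $t$ lies on the side in question. If two arcs share $e$, then $Q$ is tangent to the cubic at $P(e)$, and $t$ is the nodal corner. At any other corner $\ell_t$ is a chord of $Q$.

Near a nodal corner put $d=t_j-t_j^+$ and $d'=t_l-t_l^-$. The functions $d+d'$ and $dd'$ are local coordinates on the space of lines. The lines through $P(e)$ form the pencil $dd'=0$, which is tangent to the dual conic. So $\partial\liq$ has the equation
\[
dd'+k(d+d')^2+O(|d|^3+|d'|^3)=0,\qquad k\neq0 .
\]
Since $dd'\le0$ on $\hex$, we have $k>0$. The quadratic part has discriminant $1+4k>0$.
\end{proof}

Thus $\hex\setminus\overline\liq$ has one component $\mathcal F_V$ for each non-nodal corner $V$. It is bounded by parts of two sides and by an arc of $\partial\liq$, which we call the arc of $V$.

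\begin{Lemma}\label{edge}
Let $t$ be an interior point of the arc of $V=\{t_j=t_j^+,t_l=t_l^-\}$, of type $i$. Choose $\lambda$ so that $\zeta=\zeta(t)$ is finite. Then $\zeta$ avoids the images of the four intervals \eqref{four}, and it is a zero of $S_t'$ of order exactly two. It lies on the open arc of $\RP$ between $X_j$ and $X_l$ that does not contain $X_i$. From the side $t_j=t_j^+$ to the side $t_l=t_l^-$, both $t_j$ and $t_l$ decrease strictly along the arc of $V$.
\end{Lemma}

\begin{proof}
The line $\ell_t$ contains none of the six points $P(t_h^\pm)$. So $\zeta$ differs from each $X_h$ and from the five values $X(e)$. Hence the right side of \eqref{key} is finite and nonzero above $\zeta$.

On the support of $\mu_t$, the boundary values of $X'(u)S_t'(X(u))$ have imaginary part $\pm\pi$ or $\pm2\pi$. If $\zeta$ were in the support, $|S'_t|$ would therefore be bounded below near $\zeta$ in $\HH$. But for $t'\in\liq$ tending to $t$, the difference $S'_{t'}-S'_t$ tends to $0$ uniformly near $\zeta$, while $S'_{t'}(\zeta(t'))=0$. So $\zeta$ is off the support. Two conjugate zeros merge there, and by Lemma~\ref{zeros} the order is exactly two.

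Differentiating $S_t'(\zeta(t))=0$ along the arc gives $\sum_h dt_h/(\zeta-X_h)=0$. So $dt_h$ is proportional to $(X_{h+1}-X_{h+2})(\zeta-X_h)\neq0$, and each $t_h$ is strictly monotone. As $t_j$ starts at its maximum and $t_l$ ends at its minimum, both decrease. The ratio $dt_j/dt_l$ is a M\"obius function of $\zeta$ with zero $X_j$, pole $X_l$, and value $-1$ at $X_i$. It is positive, which locates $\zeta$.

It remains to exclude the cancelled interval $X[t_3,s+a+c]$ of Case~1. The interval $(X(s+a),X(s+a+c))$ omits $X(s)$, so it is the image under $\zeta$ of the open arc of $\{t_2=t_2^+,t_1=t_1^-\}$. On that arc $\zeta<X_1<X_3$.
\end{proof}

The corner $V_0=\{t_3=t_3^+,t_2=t_2^-\}$ is never nodal. Along its arc $\zeta$ avoids $X(s+a)$, so it runs from $X(t_3^+)$ through $\infty$ to $X(t_2^-)$. The \emph{base arc} is the part where $\zeta$ is finite and exceeds all values of $X$ at real points. On the base arc $t_3$ is a decreasing function of $\zeta$.

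\section{Steepest descent contours}\label{sec:contours}

\begin{Lemma}\label{approx}
At a fixed positive distance from the images of the intervals \eqref{four}, we have $F_t=\exp(S_t/\eps+O(\eps))$. The bound $|F_t|\le C\exp(\re S_t/\eps)$ requires a fixed positive distance only from the images of the intervals that produce poles. The corresponding statements hold for $1/F_t$ and for $F_\wh/F_\bl$.
\end{Lemma}

\begin{proof}
The first claim is the midpoint rule. For the second, write $z=X(u)$. By \eqref{add}, $\log|z-X(m)|$ is $\log|\sigma(m-u)\sigma(m+u)|$ plus a function of $m$ with bounded second derivative. Compare its value at the midpoint of a cell with its mean over the cell. For a cell at distance $n\eps\ge\eps$ from $\pm u+\Lambda$, the difference is $O(n^{-2}+\eps^2)$. For the boundedly many other cells it is bounded above. Now sum over the cells.
\end{proof}

All contours below are simple closed polygons, symmetric under conjugation and meeting $\R$ twice. For interior $t$, call $\Gamma$ \emph{standard} if it crosses $\R$ in the interiors of $\Sigma_1$ and $\Sigma_3$. Call $\Gamma'$ standard if it crosses in the interiors of $\Sigma_2$ and $\Sigma_4$. We always orient $\Gamma$ with $Y_2$ on its left and $\Gamma'$ with $Y_3$ on its left.

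Let $\Gamma$ be standard for $\wh$ and $\Gamma'$ for $\bl$. Then $\Gamma'$ can serve as $\Gamma_\bl$, and
\[
\frac1{2\pi\ii}\oint_\Gamma\frac{F_\wh(z)\,dz}{z-z'}=\one_{z'\text{ left of }\Gamma}\,F_\wh(z')-F^{(2)}_\wh(z').
\]
So Theorem~\ref{inverse} becomes
\begin{gather}
K^{-1}(\wh,\bl)=\mathcal D+\frac1{2\pi\ii}\oint_{\Gamma'}\big(\one_{\wh_3\ge\bl_3}-\one_{z\text{ left of }\Gamma}\big)\frac{F_\wh(z)}{F_\bl(z)}\,dz,\label{cross}\\
\mathcal D=\frac1{(2\pi\ii)^2}\oint_{\Gamma'}\oint_\Gamma\frac{F_\wh(z)}{F_\bl(z')}\frac{dz\,dz'}{z-z'}.\notag
\end{gather}
Let $\rho$ be the crossing of $\Gamma'$ in $\Sigma_4$ if $\wh_3\ge\bl_3$, and its crossing in $\Sigma_2$ otherwise. For $z_*\in\HH$ put
\[
\Phi(z_*)=\frac1{2\pi\ii}\int_{\bar z_*}^{z_*}\frac{F_\wh(z)}{F_\bl(z)}\,dz,\qquad\text{with the path crossing $\R$ at $\rho$}.
\]
If the contours meet in $\HH$ only at $z_*$, then \eqref{cross} reads
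\begin{equation}\label{onecross}
K^{-1}(\wh,\bl)=\mathcal D+\Phi(z_*).
\end{equation}
All integrands are regular at infinity, so the contours may be deformed on the sphere.

\begin{Lemma}\label{descent}
Let $t\in\overline\liq$ be interior to $\hex$. There are contours $\Gamma,\Gamma'$ through $\zeta=\zeta(t)$, leaving it in steepest directions, such that away from $\zeta$ and $\bar\zeta$
\[
\re S_t|_\Gamma<\re S_t(\zeta)<\re S_t|_{\Gamma'} .
\]
They are standard if $t\in\liq$. If $t\in\partial\liq$, the crossings in the two intervals $\Sigma_k$ adjacent to $\zeta$ are replaced by $\zeta$ itself.
\end{Lemma}

\begin{proof}
Let $G=\im S_t-\im S_t(\zeta)$. On $\R$ we have $\im S_t(\xi)=\pi\mu_t((\xi,\infty))$. So $G$ decreases strictly on $\Sigma_1,\Sigma_3$, increases strictly on $\Sigma_2,\Sigma_4$, and is constant on the gaps.

For $t\in\liq$ there are four sectors at $\zeta$, in which $G$ has alternating signs. By the maximum principle, each sector is joined to a point of $\RP$ by a path on which $G$ keeps its strict sign. These paths are disjoint, because two of equal sign that met would enclose one of the opposite sign. So $G$ changes sign four times on $\RP$. It therefore has exactly four zeros there, one inside each $\Sigma_k$.

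Along each of the four curves $G=0$ issuing from $\zeta$, the function $\re S_t$ is strictly monotone. There is no other critical point in $\HH$, so these curves tend to $\RP$. The paths separate them, so they end at the four zeros. A descending curve has $G>0$ on its right, so it ends in $\Sigma_1$ or $\Sigma_3$. Likewise an ascending curve ends in $\Sigma_2$ or $\Sigma_4$.

For $t\in\partial\liq$ there are three sectors in $\HH$, and $G=0$ on the gap containing $\zeta$. The same argument gives exactly two further zeros, inside the two intervals not adjacent to this gap. The descending and the ascending curve end there. In both cases we approximate the curves by polygons and reflect them.
\end{proof}

We need these contours to be stable. Let $t$ and the parameters vary near a point $t^0$ as in the lemma. We change the contours only near $\zeta(t^0)$ and its conjugate.

If $t^0\in\liq$, we move them to pass through the new critical point $z_+=z_-$, and we set $d=1$.

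If $t^0\in\partial\liq$, define $\kappa\in\R$ by $\kappa^3S_{t^0}'''(\zeta)=2$. By Weierstrass preparation, there is a coordinate $Z$, a real translate of $z/\kappa$, in which
\[
dS_t=(Z^2-d^2)(1+o(1))\,dZ .
\]
Here $o(1)$ is small on a small neighborhood. The function $d^2$ is real analytic, with nonzero gradient in $t$, and it is negative on the liquid side. If $d^2\ge0$, let $z_\pm$ be the points $Z=\pm|d|$, and start $\Gamma$ along the ray $|d|+re^{\ii\pi/3}$. If $d^2<0$, let $z_+=z_-$ be the critical point in $\HH$. In that case $\Gamma$ goes straight from $-|d|$ to $\ii|d|$ and continues along $\ii|d|+re^{\ii\pi/3}$. We add the conjugate pieces, and obtain $\Gamma'$ locally by $Z\mapsto-\bar Z$.

On each of these segments, at distance $r$ from the critical point, $\re S_t$ changes in the required direction at a rate of at least $\eta(|d|r+r^2)$. Elsewhere the strict inequalities of Lemma~\ref{descent} persist by continuity. So by Lemma~\ref{approx}, for grid triples $t'$ within $O(\eps)$ of $t$ and for $\im z\ge0$,
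\begin{equation}\label{decay}
|F_{t'}(z)|^{\pm1}\le C\exp\frac{\pm\re S_t(z_\pm)-\eta\big(|d||z-z_\pm|^2+|z-z_\pm|^3\big)}{\eps}.
\end{equation}
The upper signs apply on $\Gamma$ and the lower signs on $\Gamma'$. Also $\re S_t(z_+)\le\re S_t(z_-)$, strictly if $d^2>0$. Put $g(t)=\re S_t(z_+)$ and $\alpha(t)=(|d|^2+\eps^{2/3})^{-1/4}$. Then
\begin{equation}\label{L1}
\int_\Gamma|F_{t'}||dz|\le C\sqrt\eps\,\alpha(t)e^{g(t)/\eps},\qquad
\int_{\Gamma'}\frac{|dz|}{|F_{t'}|}\le C\sqrt\eps\,\alpha(t)e^{-g(t)/\eps}.
\end{equation}
A finite covering makes these estimates uniform on compact sets.

\section{Local statistics}\label{sec:local}

\subsection{The bulk}

\begin{Theorem}\label{bulk}
Around vertices tending to $t\in\liq$, the tiling converges locally to a translation invariant ergodic Gibbs measure. Its density $p_i(t)$ of lozenges of type $i$ is the harmonic measure, seen from $\zeta(t)$, of the arc of $\RP$ between $X_{i+1}$ and $X_{i+2}$ that does not contain $X_i$.
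\end{Theorem}

\begin{proof}
Let $\wh-\bl=\eps n$ with $n$ fixed, and apply \eqref{onecross} at the critical point. The contours cross transversally there, so \eqref{decay} gives $\mathcal D=O(\sqrt\eps)$. Hence
\[
K^{-1}(\wh,\bl)\to\frac1{2\pi\ii}\int_{\bar\zeta}^{\zeta}\prod_{i=1}^3(z-X_i)^{n_i}\,dz .
\]
The path crosses $\R$ to the right of $X_1$ if $n_3\ge0$, and between $X_2$ and $X_1$ otherwise. Since $\sum n_i=-2$, the M\"obius map sending $X_1,X_2,X_3$ to $\infty,0,1$ turns the integrand into $u^{n_2}(1-u)^{n_3}du$, up to gauge factors. This is the incomplete beta kernel, which defines the ergodic Gibbs measures \cite{ORe,KOS}. For an edge of type $i$, \eqref{local} tends to
\[
\frac1{2\pi\ii}\int_{\bar\zeta}^{\zeta}\left(\frac1{z-X_{i+1}}-\frac1{z-X_{i+2}}\right)dz=p_i(t).\qedhere
\]
\end{proof}

\subsection{The frozen corners}

For a corner $V$ of type $i$, let $H_V$ be the height function of the tiling of the plane by lozenges of type $i$, normalized to agree with $H$ at $V$. It is affine.

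\begin{Theorem}\label{frozen}
Each compact subset of $\mathcal F_V$ has a neighborhood on which $H=H_V$ with probability at least $1-Ce^{-\eta/\eps}$. On this event only lozenges of type $i$ occur there.
\end{Theorem}

\begin{proof}
Let $V'=\{t_j=t_j^+,t_l=t_l^-\}$ be any corner. By \eqref{H}, $H-H_{V'}$ is monotone, in the same sense, along the directions of the two sides leaving $V'$. So it has a deterministic sign. If it vanishes at $v$, then it vanishes on
\[
\Pi_{V'}(v)=\{t\in\hex:t_j\ge v_j,\ t_l\le v_l\}.
\]
The six functions $\eps H_{V'}$ are
\[
0,\qquad s-b-x,\qquad -b,\qquad y-x-b,\qquad s+a-x-b,\qquad t_3-t_3^+ .
\]
By \eqref{four}, each of the integers $0$, $-|Y_1|$, $|Y_2|-|Y_1|$, $-|Y_4|$ equals one of the $H_{V'}(v)$.

Let $v$ tend to a point of $\mathcal F_V$ close to an interior point of the arc of $V$. There $d^2>0$, so $\max_\Gamma\re S<\min_{\Gamma'}\re S$. The contours are thus disjoint, and on the sphere they surround the two groups $Y_k$ adjacent to $\zeta$. By \eqref{decay}, the corresponding integral in Proposition~\ref{mean} is $O(e^{-\eta/\eps})$. Markov's inequality gives $H(v)=H_{V'}(v)$ for some $V'$, except with exponentially small probability.

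By Theorem~\ref{bulk} the set $\Pi_{V'}(v)$ cannot meet $\liq$ in the limit. Its relative interior in $\hex$ is connected, contains $V'$ and meets $\mathcal F_V$. Hence $V'=V$. By the monotonicity in Lemma~\ref{edge}, the relative interiors of these sets $\Pi_V(v)$ cover $\mathcal F_V$. Take a finite subcover.
\end{proof}

\subsection{The edge}

Let $t^0$ be an interior point of the arc of a corner of type $i$, and put $j=i+1$, $l=i+2$. Evaluate $\zeta$, $\kappa$ and the $X_h$ at $t^0$. To an edge of type $i$ with midpoint $t$ attach the coordinates
\[
\st=\tfrac12\kappa^2\eps^{-1/3}S_t''(\zeta),\qquad \sx=\st^2-\kappa\eps^{-2/3}S_t'(\zeta).
\]
The map $t\mapsto(S_t'(\zeta),S_t''(\zeta))$ is a local diffeomorphism, because the numbers $\beta_h=1/(\zeta-X_h)$ are distinct. So bounded $(\st,\sx)$ describes a window of about $\eps^{-2/3}$ by $\eps^{-1/3}$ lattice steps. Along a line $t_i=\rm const$, the spacing of $\sx$ is asymptotic to $\Delta=|\kappa|\eps^{1/3}(\beta_l-\beta_j)$. This is positive by (X1) and Lemma~\ref{edge}. The extended Airy kernel is
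\[
\mathcal A(\st,\sx;\st',\sx')=\left(\int_0^\infty-\one_{\st>\st'}\int_{-\infty}^\infty\right)e^{r(\st-\st')}\Ai(\sx+r)\Ai(\sx'+r)\,dr .
\]

\begin{Theorem}\label{airy}
Take $m$ distinct edges of type $i$ near $t^0$ whose coordinates converge to $(\st_r,\sx_r)$. Assume that edges with equal limiting times lie on one line $t_i=\rm const$. Then
\[
\Delta^{-m}\,\pr(\text{none of the edges is covered})\to\det\big[\mathcal A(\st_r,\sx_r;\st_{r'},\sx_{r'})\big]_{r,r'=1}^m .
\]
\end{Theorem}

\begin{proof}
By \eqref{local} the probability is $\det[\delta_{rr'}-K(\bl^r,\wh^r)K^{-1}(\wh^r,\bl^{r'})]$. Write $\wh=\wh^r$ and $\bl=\bl^{r'}$, with coordinates $(\st,\sx)$ and $(\st',\sx')$.

Start from standard contours with one crossing in $\HH$. Slide the two real crossings adjacent to $\zeta$ towards $\zeta$, and let $z_*$ tend to $\zeta$. By Lemma~\ref{edge} no pole is met. So \eqref{onecross} holds for the contours of Lemma~\ref{descent} at $t^0$. The term $\Phi(\zeta)$ is now an integral over a loop passing upwards through $\rho$ and downwards through $\zeta$.

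Put $z=\zeta+\kappa\eps^{1/3}Z$ and $E(Z)=(Z+\st)^3/3-\sx(Z+\st)$, and define $\tilde E$ in the same way from $(\st',\sx')$. By Lemma~\ref{approx} and Taylor's formula,
\[
K(\bl^r,\wh^r)\frac{F_\wh(z)}{F_\bl(z')}\to(\beta_j-\beta_l)e^{E(Z)-\tilde E(Z')},
\]
up to a conjugation that does not affect determinants. Near $\zeta$ the cubic terms dominate, and the rest of the contours contributes an exponentially small amount.

The interval $\Sigma_k$ adjacent to $\zeta$ on the left has $k$ odd exactly when $\Gamma$ leaves $\zeta$ at the angle $\pi/3$, that is, when $\kappa>0$. This is also exactly when $\Gamma$ and $\Gamma'$ pass $\zeta$ in the same vertical direction. Hence, with both contours oriented upwards,
\[
-\frac{K\mathcal D}\Delta\to\frac1{(2\pi\ii)^2}\iint\frac{e^{E(Z)-\tilde E(Z')}}{Z-Z'}\,dZ\,dZ'=\int_0^\infty e^{r(\st-\st')}\Ai(\sx+r)\Ai(\sx'+r)\,dr .
\]

We turn to $\Phi(\zeta)$. The poles of $F_\wh/F_\bl$ cluster at those $X_h$ for which $\wh_h<\bl_h$. If there are two clusters, $\rho$ lies on the arc between them that contains the third $X_h$. By Lemma~\ref{edge}, $\Phi(\zeta)$ therefore vanishes unless $\wh_j<\bl_j$ and $\wh_l<\bl_l$. For two edges on one line this happens only when they coincide. Then $K\Phi(\zeta)=1$ cancels $\delta_{rr'}$.

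If $\st\neq\st'$, then $\wh-\bl=\eps^{1/3}(\omega+o(1))$, where
\[
\sum\omega_h=\sum\omega_h\beta_h=0,\qquad -\tfrac12\kappa^2\sum\omega_h\beta_h^2=\st-\st'.
\]
Since $\beta_i$ lies between $\beta_j$ and $\beta_l$, both $\omega_j$ and $\omega_l$ have the sign of $\st'-\st$. So the loop contributes only when $\st>\st'$, and then $\omega_i>0$.

Take for the loop the circle through $\zeta$ on which $|z-X_j|/|z-X_l|$ is constant. On it $\sum\omega_h\log|z-X_h|$ is a constant plus $\omega_i\log|(z-X_i)/(z-X_j)|$. This function has a unique maximum, which is nondegenerate and is attained at $\zeta$. Lemma~\ref{approx} and Laplace's method give
\[
-\frac{K\Phi(\zeta)}\Delta\to-\frac1{2\pi\ii}\int_{\ii\R}e^{E(Z)-\tilde E(Z)}dZ=-\int_\R e^{r(\st-\st')}\Ai(\sx+r)\Ai(\sx'+r)\,dr .
\]
The last equality follows from $\int_\R e^{ur}\Ai(r)\,dr=e^{u^3/3}$ for $\re u>0$.
\end{proof}

\section{The height function}\label{sec:height}

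\subsection{Decay of the kernel}

Let $\wh,\bl$ stay near a compact subset of the interior of $\hex$, at any distance from each other. In the definition of $\Phi$ we also allow the crossing in $\Sigma_4$ to be replaced by a point to the right of $\Sigma_4$.

\begin{Lemma}\label{single}
For $z_*$ in a compact subset of $\HH$ we have $|\Phi(z_*)|\le C|F_\wh(z_*)/F_\bl(z_*)|$. If $|\wh-\bl|$ is below a small constant, the bound gains a factor $\eps/|\wh-\bl|$.
\end{Lemma}

\begin{proof}
Let $P_i$ be the image under $X$ of the interval between $\wh_i$ and $\bl_i$. Call $i$ \emph{polar} if $\wh_i<\bl_i$. One or two indices are polar. The measure $\nu=\mu_\wh-\mu_\bl$ has mass $-2\eps$. It is nonnegative off the polar intervals, and by (X2) it is nonpositive on them.

Remove the polar intervals from $\RP$, and let $W$ be the component that contains $\rho$. It contains a neighborhood of $\rho$ of fixed size. We claim that $\nu\le0$ off $W$. This is clear if one index is polar. By (X1) along the segment from $\wh$ to $\bl$, both the left and the right endpoints of $P_2,P_1,P_3$ increase in this order. This settles the remaining cases:
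\begin{itemize}
\item if $1,2$ are polar, $\rho$ and the rest of $P_3$ lie to the right of both $P_1$ and $P_2$;
\item if $1,3$ are polar, $\rho$ and the rest of $P_2$ lie to the left of both $P_1$ and $P_3$;
\item if $2,3$ are polar, $\rho$ and the rest of $P_1$ lie between $P_2$ and $P_3$.
\end{itemize}

Map $\HH$ to the unit disc so that $z_*$ goes to $0$ and $W$ to $\{e^{\ii\theta}:|\theta|<\theta_0\}$. Then $\theta_0\ge\eta$. We may compute $\Phi$ along the radius $0\le r\le1$ and its reflection. By Lemma~\ref{approx}, on this radius
\[
\left|\frac{F_\wh}{F_\bl}\,dz\right|\le C\left|\frac{F_\wh(z_*)}{F_\bl(z_*)}\right|e^{U(r)/\eps}dr,\qquad U(r)=\int\log|r-e^{\ii\theta}|\,d\nu .
\]
The function $k_r(\theta)=\partial_r\log|r-e^{\ii\theta}|$ has derivative at most $-(1-r)/16$ with respect to $\cos\theta$. Hence
\[
U'(r)=\int\big(k_r(\theta)-k_r(\theta_0)\big)\,d\nu-2\eps k_r(\theta_0)\le C\eps ,
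\]
which gives the first bound.

If $|\wh-\bl|$ is small, the $P_i$ are uniformly separated. The positive part of $\nu$ then stays away from the ends of $W$ and has mass at least $\eta|\wh-\bl|-C\eps$. So $U'(r)\le C\eps-\eta(1-r)|\wh-\bl|$, which gives the second bound.
\end{proof}

Fix distinct points $o_1,\dots,o_m$ on the base arc and small discs $U_r$ around them. Fix also a compact set $\mathcal K\subset\liq$ and $\delta>0$.

\begin{Lemma}\label{bound}
Let $\wh,\bl$ lie in $\mathcal K\cup U_1\cup\dots\cup U_m$. Suppose that both lie in $\mathcal K$, or that one lies in some $U_r$ and the other is at distance at least $\delta$ from $U_r$. Then
\[
|K^{-1}(\wh,\bl)|\le C\,e^{(g(\wh)-g(\bl))/\eps}\,\frac{\eps\,\alpha(\wh)\alpha(\bl)}{|\wh-\bl|}.
\]
If $|\wh-\bl|\ge\delta$, all terms of \eqref{cross} are exponentially smaller than this, except the part of $\mathcal D$ near the critical points.
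\end{Lemma}

\begin{proof}
Use the contour $\Gamma$ of $\wh$ and the contour $\Gamma'$ of $\bl$. After tilting sides slightly, they meet in boundedly many points. For $\wh\in U_r$, the contour $\Gamma$ crosses $\R$ near $\zeta(o_r)$ instead of in $\Sigma_1$. For $\bl\in U_{r'}$, the contour $\Gamma'$ crosses near $\zeta(o_{r'})$ instead of in $\Sigma_4$. Formula \eqref{cross} remains valid. The four real crossings are uniformly separated, so the contours meet only at a fixed distance from $\R$.

The crossing of $\Gamma'$ in $\Sigma_2$ is to the left of $\Gamma$. If $\wh_3<\bl_3$, its other crossing is to the right of $\Gamma$. This needs an argument only when $\wh\in U_r$ and $\bl\in U_{r'}$. In that case $\zeta(o_{r'})<\zeta(o_r)$, because $t_3$ decreases with $\zeta$ on the base arc. So the single integral in \eqref{cross} runs over arcs that meet $\R$ only at $\rho$. It is therefore a sum of terms $\pm\Phi(z_*)$ with $z_*\in\Gamma\cap\Gamma'\cap\HH$.

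Suppose $|\wh-\bl|$ is bounded below. Then the critical points of $\wh$ and $\bl$ are uniformly separated. Each $z_*$ is far from one of them, so $\Phi(z_*)$ is exponentially small by Lemma~\ref{single} and \eqref{decay}. In $\mathcal D$, when $z'$ is within $\eps$ of $\Gamma$, push $\Gamma$ locally away from $z'$ by $\eps$. This changes $|F_\wh|$ by a bounded factor. So in estimates we may replace $|z-z'|$ by $|z-z'|+\eps$. By \eqref{decay} only neighborhoods of the critical points contribute, and \eqref{L1} gives the bound.

Suppose finally that $\wh,\bl\in\mathcal K$ are close. Lemma~\ref{single} bounds the single integral. Near their critical points $\zeta,\zeta'$ the contours are uniformly transversal segments. So \eqref{decay} gives $|\mathcal D|\le Ce^{(g(\wh)-g(\bl))/\eps}\eps/(\sqrt\eps+|\zeta-\zeta'|)$. It remains to note that $\zeta$ is bi-Lipschitz on $\mathcal K$.
\end{proof}

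\subsection{Fluctuations and limit shape}

Extend $H$ to $\hex$ by its value at a nearest vertex, and put $\bar H=H-\E H$. Let
\[
\mathcal G(t,t')=\frac1{2\pi^2}\log\left|\frac{\zeta(t)-\overline{\zeta(t')}}{\zeta(t)-\zeta(t')}\right| .
\]

\begin{Theorem}\label{gff}
For distinct $t^1,\dots,t^m\in\liq$,
\[
\E\prod_{r=1}^m\bar H(t^r)\to\sum_{\text{\rm pairings}}\ \prod_{\{r,r'\}}\mathcal G(t^r,t^{r'}).
\]
For continuous $\varphi$ with compact support in $\liq$, the variable $\int\varphi\bar H$ converges in moments and in law to a centered Gaussian of variance $\iint\varphi(t)\varphi(t')\mathcal G(t,t')$. In this sense $\sqrt\pi\,\bar H$ converges to the pullback by $\zeta$ of the Dirichlet Gaussian free field on $\HH$.
\end{Theorem}

\begin{proof}
\emph{Reduction to sums over paths.} Join a point of $U_r\cap\mathcal F_{V_0}$ to $t^r$ by a polygonal lattice path that crosses $\partial\liq$ once, transversally. Take the paths disjoint. By Theorem~\ref{frozen}, $H$ vanishes at their starting points except with exponentially small probability. By \eqref{local} and \eqref{H}, the moment is, up to an exponentially small error,
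\begin{equation}\label{sum}
\sum\ \prod_r\big(\pm K(\bl^r,\wh^r)\big)\det\big[\one_{r\ne r'}K^{-1}(\wh^r,\bl^{r'})\big].
\end{equation}
Here $(\wh^r,\bl^r)$ runs over the edges of the $r$th path, and the sign records the direction in which the edge is traversed.

Apply Lemma~\ref{bound}. The factors $e^{\pm g/\eps}$ cancel, and each edge contributes $O(\eps\alpha^2)$. Since $d^2$ vanishes to first order along the path, the edges within distance $\delta'$ of $\partial\liq$ contribute $O(\sqrt{\delta'})$ in total. We may thus work in a compact subset of $\liq$ and let $\delta'\to0$ afterwards.

\emph{The limit.} By Lemma~\ref{bound} and Laplace's method, up to an error $o(\eps)e^{(g(\wh)-g(\bl))/\eps}$,
\[
K^{-1}(\wh,\bl)=\frac1{(2\pi\ii)^2}\sum_{z\in\{\zeta,\bar\zeta\}}\ \sum_{z'\in\{\zeta',\bar\zeta'\}}\frac{A_\wh(z)B_\bl(z')}{z-z'},
\]
where $\zeta$, $\zeta'$ are the critical points for $\wh$, $\bl$. For the two triangles of a single edge,
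\[
A_\wh(\zeta)=uF_\wh(\zeta)\sqrt{2\pi\eps/|S''(\zeta)|},\qquad B_\bl(\zeta)=\ii uF_\bl(\zeta)^{-1}\sqrt{2\pi\eps/|S''(\zeta)|}.
\]
Here $u$ is the unit direction of steepest descent, so $u^2=-|S''|/S''$. The values at $\bar\zeta$ are minus the conjugates of these.

Let $\delta\zeta$ be the increment of $\zeta$ along the edge, in the direction used in \eqref{H}. The increment of $S'(\zeta)$ at fixed $\zeta$ is $\eps K F_\wh(\zeta)/F_\bl(\zeta)+o(\eps)$, and it equals $-S''\delta\zeta+o(\eps)$. Therefore
\[
\frac{KA_\wh(\zeta)B_\bl(\zeta)}{(2\pi\ii)^2}=\frac{\delta\zeta}{2\pi\ii}+o(\eps),\qquad
\frac{KA_\wh(\bar\zeta)B_\bl(\bar\zeta)}{(2\pi\ii)^2}=-\frac{\overline{\delta\zeta}}{2\pi\ii}+o(\eps).
\]
The two mixed products have the form $\eps\exp(\pm2\ii\im S_t(\zeta)/\eps)$ times a function that is continuous on each straight piece of the path. Along an edge of type $i$ the phase advances by $\pm2\pi p_i+o(1)$ modulo $2\pi$, and $0<p_i<1$. Summation by parts shows that the terms containing a mixed product tend to zero.

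So \eqref{sum} converges to
\[
\frac1{(2\pi\ii)^m}\int_{\overline{\zeta(t^1)}}^{\zeta(t^1)}\cdots\int_{\overline{\zeta(t^m)}}^{\zeta(t^m)}\det\left[\frac{\one_{r\neq r'}}{z_r-z_{r'}}\right]dz_m\cdots dz_1,
\]
taken along disjoint symmetric paths. By \cite{K2} the determinant equals $\sum_{\rm pairings}\prod(z_r-z_{r'})^{-2}$. Each pair integrates to $\mathcal G(t^r,t^{r'})$. This proves the first claim.

\emph{A uniform bound.} Let the $t^r$ lie in a fixed compact subset of $\liq$, at mutual distances at least $\delta\ge C\eps$. We show that
\begin{equation}\label{logbound}
\Big|\E\prod_r\bar H(t^r)\Big|\le C(1+|\log\delta|)^m .
\end{equation}
Identify $\liq$ with $\R^2$ by a diffeomorphism, and fix distinct unit vectors $u_1,\dots,u_m$. Number the points so as to maximize $\sum\langle t^r,u_r\rangle$. Then $\langle t^r-t^{r'},u_r-u_{r'}\rangle\ge0$, so for $h,h'\ge0$
\[
\langle t^r+hu_r-t^{r'}-h'u_{r'},\ u_r-u_{r'}\rangle\ge(h+h')(1-\langle u_r,u_{r'}\rangle).
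\]
Together with the triangle inequality, this shows that $t^r+hu_r$ and $t^{r'}+h'u_{r'}$ are at distance at least $\eta(\delta+h+h')$.

Follow these rays to a large circle, and continue along fixed disjoint paths to the discs $U_r$. Use lattice approximations of these paths in \eqref{sum}. By Lemma~\ref{bound}, an edge at distance $h$ along a path contributes $O(\eps\alpha^2/(\delta+h))$. Summing gives \eqref{logbound}.

Now apply \eqref{logbound} to $2m$ points at distances of order $\eps$ from $t$ and from each other. At these points $\bar H=\bar H(t)+O(1)$, so the product is at least $\frac12\bar H(t)^{2m}-C$. Hence
\begin{equation}\label{point}
\E\bar H(t)^{2m}\le C|\log\eps|^{2m}.
\end{equation}
By H\"older's inequality, tuples with $\delta<C\eps$ contribute $o(1)$ to $\E(\int\varphi\bar H)^m$. On the rest, \eqref{logbound} permits dominated convergence. The limiting moments are Gaussian, which proves the second claim.
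\end{proof}

\begin{Theorem}\label{shape}
The function $\eps H$ converges uniformly, in probability. The limit is $\pi^{-1}\im S_t(\zeta(t))$ on $\overline\liq$, and it is the affine function $\lim\eps H_V$ on $\mathcal F_V$.
\end{Theorem}

\begin{proof}
The differential of $\pi^{-1}\im S_t(\zeta(t))$ is $\pi^{-1}\sum\arg(\zeta-X_i)\,dt_i$. Its value on $e_{i+1}-e_{i+2}$ is $p_i-\one_{i=1}$. By Theorem~\ref{bulk} this is the limiting mean of the increment \eqref{H}. The function vanishes on the base arc, and so does $H_{V_0}$. Summing along a path from $\mathcal F_{V_0}$ gives convergence of the mean on $\liq$. Then \eqref{point} gives convergence in probability. Theorem~\ref{frozen} covers the corners. The convergence is uniform because $H$ changes by at most one along an edge.
\end{proof}

\begin{Remark}
We have not determined the local limits at the nodes or at the points where $\partial\liq$ touches a side. For other polygons we expect $Q$ to be replaced by a curve of higher degree through the points of the cubic that correspond to the sides, as in \cite{KO}. We do not prove this.
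\end{Remark}

\appendix

\section{The trinodal hexagon}\label{app}

By Theorem~\ref{geometry}, three nodes occur exactly when all three inequalities of Case~1 are equalities. For the regular hexagon, simulated in \cite[Appendix~B]{Bet}, this means $a=b=c=1/6$, $s=1/12$ and $\gamma=1/4$.

\begin{Proposition}
For these parameters the angle $\vartheta$ of $\liq$ at each node satisfies
\[
\tan^2\frac\vartheta2=3\,\frac{\wp(1/3)-\wp(1/2)}{\wp(1/6)-\wp(1/2)} .
\]
If $p=0$, then $\liq$ is the open equilateral triangle spanned by the three nodes.
\end{Proposition}

\begin{proof}
Write the cubic as $\mathsf y^2=4\prod_k(\mathsf u-\epsilon_k)$ with $\epsilon_1=\wp(1/2)$, and put $w=\wp(1/6)$. The conic is tangent to it at $u-\gamma/3=\pm1/6$ and $1/2$, so it is
\[
\mathsf y^2=4(\mathsf u-\epsilon_1)\big[(\mathsf u-\epsilon_2)(\mathsf u-\epsilon_3)-(\mathsf u-w)^2\big].
\]
Let $D=(\epsilon_1-\epsilon_2)(\epsilon_1-\epsilon_3)$, which equals $(w-\epsilon_1)(\wp(1/3)-\epsilon_1)$. Near $(\epsilon_1,0)$ the two curves are, to leading order, $\mathsf y^2=4D(\mathsf u-\epsilon_1)$ and $\mathsf y^2=4(D-(w-\epsilon_1)^2)(\mathsf u-\epsilon_1)$. So the chord of the cubic with local parameters $d,d'$ is tangent to the conic when, to leading order,
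\[
D(d-d')^2=(w-\epsilon_1)^2(d+d')^2 .
\]
In the Euclidean metric of the hexagon, $\tan(\vartheta/2)=\sqrt3\,|d+d'|/|d-d'|$. This gives the formula at one node, and rotational symmetry gives it at the others.

For $p=0$ put $w_i=e^{2\pi\ii(t_i-\gamma/3)}$ and $T=w_1+w_2+w_3$. The equation of $\ell_t$ restricts on the cubic to $\prod(z-w_i)=z^3-Tz^2+\bar Tz-1$. So $T\in\C$ is a real affine coordinate on the space of lines. The nodes are at $T=-1$ and $T=e^{\pm\pi\ii/3}$, and the corresponding pencils are tangent to the unit circle there. Hence the dual conic is $|T|=1$. Finally,
\[
|T|^2=1-8\cos\pi(t_2-t_1)\,\cos\pi(t_3-t_2)\,\cos\pi(1+t_1-t_3).
\]
The three differences on the right are nonnegative and add up to $1$. So $|T|<1$ exactly when all three are less than $1/2$, which is the stated triangle.
\end{proof}

\end{document}
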